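\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Mean}{\mathbf{E}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcM}{\mathcal{M}}
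\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}

\title[K-stability and rigidity of symmetric powers]{K-stability and birational rigidity of\\ symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We measure the failure of birational rigidity by the relative volume of the linear systems whose Sarkisov degree can be lowered. For the symmetric powers of a Fano variety $X$ of dimension at least three, we prove that this number tends to $0$, $1/2$ or $1$ according as $X$ is K-stable, K-semistable but not K-stable, or K-unstable. Thus K-stability is equivalent to asymptotic birational rigidity. In the unstable case the rate of convergence is the invariant that governs the K\"ahler--Ricci flow.
\end{abstract}

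\maketitle

\section{Introduction} \label{sec:intro}

We work over $\mbC$. Fano varieties are normal, projective, $\mbQ$-factorial and terminal, and they may have any Picard number.

The purpose of this article is to characterize K-stability, and with it the existence of K\"ahler--Einstein metrics when the automorphism group is finite, in terms of birational maps to Mori fiber spaces.

A Fano variety of Picard number one is {\it birationally rigid} if it is the only Mori fiber space in its birational class. It is {\it birationally superrigid} if moreover all its birational self-maps are biregular. Odaka and Okada \cite{OO} proved slope stability of superrigid Fano manifolds under additional hypotheses. Kim, Okada and Won \cite{KOW} computed alpha invariants of rigid Fano threefolds of codimension two and three, and conjectured that birational rigidity implies K-stability. Okada \cite{Ok} has confirmed this for quasi-smooth threefold weighted complete intersections. In arbitrary dimension the following is known.

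\begin{Thm}[Stibitz--Zhuang \cite{SZ}]
A birationally superrigid Fano variety $X$ with $\alpha (X) \ge 1/2$ is K-stable.
\end{Thm}

These results go in one direction only, and the naive converse is false: a smooth intersection of two quadrics in $\mbP^5$ is both K-stable \cite{AGP} and rational. We show that there is nevertheless an exact equivalence. To state it we make rigidity quantitative.

Let $V$ be a Fano variety of dimension $d$, and let $\mcM \subset \left| -m K_V \right|$ be a mobile linear system. Take a resolution $W \to V$ on which the birational transform $\mcM_W$ is free. The {\it relative volume} of $\mcM$ is
\[
\nu (\mcM) = \frac{(\mcM_W)^d}{(-m K_V)^d} \in [0,1].
\]
For a birational map $f \colon V \dashrightarrow V'$ to a Mori fiber space $V' \to B$, define the degree $\mu_f (\mcM)$ by $f_* \mcM + \mu_f (\mcM) K_{V'} \equiv_B 0$. This is the number that the Sarkisov program tries to lower. We say that $f$ {\it simplifies} $\mcM$ if $\mu_f (\mcM) < m$.

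\begin{Def}
The {\it superrigidity defect} $\sd (V)$ is the supremum of $\nu (\mcM)$ over all $m$ and all $\mcM$ that are simplified by some $f$. The {\it rigidity defect} $\rd (V)$ is defined in the same way, using only those $f$ whose target $V' \to B$ is not isomorphic to $V \to \Spec \mbC$. An empty supremum is $0$.
\end{Def}

We have $0 \le \rd (V) \le \sd (V) \le 1$. When the Picard number is one, $V$ is birationally rigid if and only if $\rd (V) = 0$, and superrigid if and only if $\sd (V) = 0$ (Lemma \ref{lem:NF}).

If $X$ is a Fano variety of dimension at least $3$, then $\Sym^k X = X^k/\mfS_k$ is a Fano variety of the same Picard number (Section \ref{sec:ram}). Our main theorem is the following.

\begin{Thm} \label{mainthm}
Let $X$ be a Fano variety of dimension $n \ge 3$. Then
\[
\lim_{k \to \infty} \rd (\Sym^k X) = \lim_{k \to \infty} \sd (\Sym^k X) =
\begin{cases}
0 & \text{if $X$ is K-stable}, \\
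1/2 & \text{if $X$ is K-semistable, not K-stable}, \\
1 & \text{if $X$ is K-unstable}.
\end{cases}
\]
\end{Thm}

No assumption is made on the alpha invariant, the Fano index or the Cartier index. In its asymptotic form, then, the conjecture of \cite{KOW} holds together with its converse. The theorem does not decide that conjecture for an individual variety, because it uses the symmetric powers of $X$ and not $X$ alone.

A Fano variety with finite automorphism group has a K\"ahler--Einstein metric exactly when it is K-stable (see \cite{LXZ} and the references there). This gives a birational criterion for such metrics, which can also be put in terms of a single power.

\begin{Cor} \label{cor:KE}
For a Fano variety $X$ of dimension $n \ge 3$, the following are equivalent.
\begin{enumerate}
\item $X$ is K-stable.
\item $\rd (\Sym^k X) \to 0$ as $k \to \infty$.
\item $\sd (\Sym^k X) < 1/3$ for some $k \ge n+2$.
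\end{enumerate}
If $\operatorname{Aut} (X)$ is finite, they hold if and only if $X$ admits a K\"ahler--Einstein metric.
\end{Cor}

The defects also measure how unstable $X$ is. For a divisorial valuation $v$, let $A_X (v)$ be its log discrepancy and $\mathrm{DH}_v$ its Duistermaat--Heckman probability measure (Section \ref{sec:val}). Set
\[
h (X) = \inf_v \left( A_X (v) + \log \int \exp (-t) \, \mathrm{DH}_v (dt) \right) \le 0.
\]
By Han and Li \cite{HL}, this is the infimum of the non-Archimedean $H$-functional. For smooth $X$ it is attained by the degeneration that the K\"ahler--Ricci flow produces, and it determines the supremum of Perelman's entropy \cite{DS}.

\begin{Thm} \label{thm:rate}
Let $X$ be a Fano variety of dimension $n \ge 3$. Then
\[
\lim_{k \to \infty} \frac{1}{k} \log \bigl( 1 - \rd (\Sym^k X) \bigr) = \lim_{k \to \infty} \frac{1}{k} \log \bigl( 1 - \sd (\Sym^k X) \bigr) = h (X).
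\]
\end{Thm}

The lower bounds for the defects come from the product of $k$ copies of a destabilizing valuation. The upper bounds are harder, since they must hold for every maximal singularity on $\Sym^k X$. We first show that any divisorial valuation on $X^k$ is dominated in volume by a product valuation of the same log discrepancy. This refines the inversion of adjunction argument in Zhuang's product theorem \cite{Zh}, and it turns the volume into a tail probability for a sum of independent random variables. A few summands may be so large that the sum does not concentrate. We remove them using the symmetry and the Brunn--Minkowski inequality, in the spirit of the sharp threshold theorem of Friedgut and Kalai \cite{FK}.

Products have been used before on both sides. Pukhlikov \cite{Pu} proved superrigidity of products of superrigid Fano varieties with $\alpha \ge 1$. Berman's Gibbs stability \cite{Be} concerns the log canonical threshold of one determinantal divisor on a high power of $X$.

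\section{Preliminaries} \label{sec:prelim}

From now on $X$ is a Fano variety of dimension $n \ge 3$. We fix a resolution $\tilde{X} \to X$ and an integer $\iota \ge 2$ such that $\iota K_X$ is Cartier. We write $Z_k = \Sym^k X$, and $\pi \colon X^k \to Z_k$ for the quotient map.

The article is organized as follows. Section \ref{sec:comp} contains three estimates for valuations on $X^k$. Sections \ref{sec:upper} and \ref{sec:lower} bound the defects from above and from below. Since $\rd \le \sd \le 1$, Theorems \ref{mainthm} and \ref{thm:rate} and Corollary \ref{cor:KE} follow from Propositions \ref{prop:upper} and \ref{prop:lower}.

\subsection{Mobile linear systems}

\begin{Lem} \label{lem:NF}
Let $V$, $d$, $\mcM$, $m$ and $W$ be as in the introduction.
\begin{enumerate}
\item If some map simplifies $\mcM$, then $\frac{1}{m} \ord_F \mcM > A_V (F) - 1$ for some exceptional prime divisor $F$ over $V$.
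\item Suppose that $K_W + \frac{\lambda}{m} \mcM_W$ is not pseudo-effective for a rational number $1 \le \lambda < m$. Then there is a map $f$ with $\mu_f (\mcM) < m/\lambda$. If $\nu (\mcM) \ge \lambda^{-d}$, its target is not isomorphic to $V \to \Spec \mbC$.
\item If $V$ has Picard number one, then it is birationally rigid $($resp.\ superrigid$)$ if and only if $\rd (V) = 0$ $($resp.\ $\sd (V) = 0)$.
\end{enumerate}
\end{Lem}

\begin{proof}
If there is no $F$ as in (1), then $K_W + \frac{1}{m} \mcM_W$ is $\mbQ$-linearly equivalent to an effective divisor for every choice of $W$. Take $W$ dominating $V'$, push forward, and restrict to a general fiber of $V' \to B$. We get $\mu_f (\mcM) \ge m$.

We prove (2). For general $M \in \mcM_W$ the pair $(W, \frac{\lambda}{m} M)$ is terminal. By \cite[Corollary 1.3.3]{BCHM} it has a minimal model program ending with a fibration $V' \to B$ of relative Picard number one. The steps depend only on the class of $M$, so we may assume that no component of $M$ is contracted. Then $V'$ is terminal, $V' \to B$ is a Mori fiber space, and $\lambda \mu_f (\mcM) < m$. If $V' \cong V$ and $B$ is a point, then $(\mcM_W)^d \le \mu_f (\mcM)^d (-K_V)^d$, so that $\nu (\mcM) < \lambda^{-d}$.

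For (3), suppose that $f$ is not an isomorphism. Take a sufficiently divisible very ample system $\left| -\mu K_{V'} + H \right|$, where $H$ is the pullback of an ample divisor on $B$. Its transform $\mcM \subset \left| -m K_V \right|$ has $\nu (\mcM) > 0$, and $m > \mu$ by the Noether--Fano inequalities \cite[Theorem 4.2]{Co}. This proves the ``if'' part. The other part is clear.
\end{proof}

\subsection{Valuations as random variables} \label{sec:val}

A {\it divisorial valuation} is $v = c \ord_E$, where $E$ is a prime divisor over the variety and $c \ge 0$ is real. In particular the trivial valuation is allowed. The restriction of a divisorial valuation to a subfield containing $\mbC$ is again divisorial \cite[Section 2]{Zh}. We omit pullbacks to birational models from the notation for volumes.

For $v = c \ord_E$ on $X$ with $c > 0$, let $Y_v$ be a random variable with
\[
\Prob (Y_v \ge t) = \frac{\vol (-K_X - (t/c) E)}{(-K_X)^n} \qquad (t \ge 0).
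\]
For trivial $v$ we set $Y_v = 0$. The law of $Y_v$ is $\mathrm{DH}_v$. Its mean is denoted by $S (v)$ and its support by $[0, T (v)]$.

A basis of a space of sections is {\it adapted} to $v$ if each subspace $\{ v \ge t \}$ is spanned by a part of it. Let $l > 0$ be rational and let $\{ s_i \}$ be an adapted basis of $H^0 (-m l K_X)$. Then the distribution of the numbers $v (s_i)/m$ converges weakly to that of $l Y_v$ as $m \to \infty$ through sufficiently divisible integers \cite[Theorem 1.11]{BC}.

Write $\alpha = \alpha (X) > 0$ for the alpha invariant and $\delta = \delta (X)$ for the stability threshold.

\begin{Thm}[{\cite[Theorems B and C]{BJ}, \cite{LXZ}}] \label{thm:delta}
We have $\alpha = \inf A_X (v)/T (v)$ and $\delta = \inf A_X (v)/S (v)$, where $v$ runs over the nontrivial divisorial valuations. The variety $X$ is K-semistable if and only if $\delta \ge 1$, and K-stable if and only if $\delta > 1$. If $\delta \le 1$, the second infimum is attained.
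\end{Thm}

For nontrivial $v$, the law of $Y_v$ has a density $g$, which is a multiple of a restricted volume. The function $g^{1/(n-1)}$ is concave on $(0, T (v))$, and $S (v) \le \frac{n}{n+1} T (v)$ (see \cite[Proposition 2.1]{Fu} and its proof). In particular $g$ is log-concave. Concavity gives $g (\eta t) \ge \eta^{n-1} g (t)$ for $0 < \eta < 1$, and likewise at the other endpoint. Hence
\begin{equation} \label{eq:tails}
\Prob (Y_v \le \eta T (v)) \ge \eta^n, \qquad \Prob (Y_v \ge (1-\eta) T (v)) \ge \eta^n.
\end{equation}
For $\eta = 1/3$, one of these two events forces $|Y_v - S (v)| \ge T (v)/6$. Therefore
\begin{equation} \label{eq:var}
S (v) \le T (v) \le C_n \sqrt{\Var Y_v}, \qquad C_n = 6 \cdot 3^{n/2}.
\end{equation}

We use two standard facts about a sum $Y = \sum Y_j$ of independent variables.
\begin{itemize}
\item If $|Y_j - \Mean Y_j| \le b$ for all $j$ and $\Var Y = s^2 > 0$, then the distribution function of $(Y - \Mean Y)/s$ differs from the standard normal one by at most $b/s$ (Berry--Esseen).
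\item If the $Y_j$ have log-concave densities, then the density and the distribution function of $Y$ are log-concave, and $\Prob (Y \ge \Mean Y) \ge \exp (-1) > 1/3$ (Pr\'ekopa, Gr\"unbaum; see \cite[Section 5]{LV}).
\end{itemize}

\section{Estimates on powers} \label{sec:comp}

The variety $X^k$ is terminal, as one sees on the resolution $\tilde{X}^k$. For $l = (l_1, \dots, l_k) \in \mbQ_{>0}^k$ we set $L_l = - \sum_j l_j \operatorname{pr}_j^* K_X$.

Let $G$ be a prime divisor over $X^k$ and $u = \ord_G$. Let $u_j$ be the restriction of $u$ to the function field of the product $X^j$ of the first $j$ factors. We define the {\it increments} of $u$ by
\[
a_j = A_{X^j} (u_j) - A_{X^{j-1}} (u_{j-1}) \qquad (1 \le j \le k),
\]
where the last term is $0$ for $j = 1$. They lie in $\frac{1}{\iota} \mbZ$, because each $u_j$ takes integer values. Their sum is $A_{X^k} (G)$.

\subsection{Comparison with product valuations}

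\begin{Lem} \label{lem:dom}
We have $a_j \ge 0$ for all $j$. For every $\eps > 0$ there are divisorial valuations $v_1, \dots, v_k$ on $X$ with $A_X (v_j) = a_j$ such that
\[
\frac{\vol (L_l - t G)}{\vol (L_l)} \le \Prob \Bigl( (1+\eps) \sum_{j=1}^k l_j Y_j \ge t \Bigr)
\]
for all $l$ and all $t > 0$, where the variables $Y_j = Y_{v_j}$ are independent.
\end{Lem}

\begin{proof}
Fix $j$ and put $U = X^{j-1}$. We will construct $v = v_j$ with the following property. Let $R_1$ be the space of sections of a line bundle on $U$, let $L$ be a Cartier multiple of $-K_X$, and let $\{ s_i \}$ be a basis of $R_2 = H^0 (X, L)$ adapted to $v$. Then for all real $t$,
\begin{equation} \label{eq:count}
\dim \{ s \in R_1 \otimes R_2 \mid u_j (s) \ge t \} \le \sum_i \dim \{ s \in R_1 \mid u_{j-1} (s) \ge t - (1+\eps) v (s_i) \}.
\end{equation}
Granting this, induction bounds $h^0 (m (L_l - t G))$ by the number of tuples of adapted basis elements $s^{(j)} \in H^0 (-m l_j K_X)$ with $(1+\eps) \sum_j v_j (s^{(j)}) \ge m t$. This is a closed condition, so the lemma follows by weak convergence.

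Write $u_{j-1} = c \ord_F$ with $c > 0$, where $F$ is a smooth prime divisor on a smooth model $U'$ of $U$. If $u_{j-1}$ is trivial, put instead $F = U'$ and $c = 0$. The center of $u_j$ on $U' \times X$ lies in $F \times X$ and dominates $F$. If it equals $F \times X$, then $u_j$ is $c \ord_{F \times X}$ or is trivial. In this case $a_j = 0$, and \eqref{eq:count} holds with $v$ trivial. So we assume that the center is smaller.

{\it Step 1: restriction to a fiber.} Let $\kappa = \mbC (F)$. For $q \in \mbZ$ let $\mfa_q$ be the ideal sheaf $\{ u_j \ge q \}$ on $U' \times X$, and let $\mfb_q$ be its restriction to the generic fiber $X_{\kappa}$ of $F \times X \to F$. These ideals are nonzero. We claim that
\begin{equation} \label{eq:lct}
a_j > 0 \quad \text{and} \quad \lct (X_{\kappa}, \mfb_q) \le a_j/q \quad (q > 0).
\end{equation}
If $c = 0$ this is clear, since $u_j$ is then a valuation on $X_{\kappa}$ of log discrepancy $a_j$. If $c > 0$, the log discrepancy of $u_j$ for the plt pair $(U' \times X, F \times X)$ is
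\[
A_{X^j} (u_j) - c (A_U (F) - 1) - c = a_j.
\]
Thus $a_j > 0$. After adding $\mfa_q$ with coefficient $a_j/q$, the pair is not plt at the generic point of the center of $u_j$. Inversion of adjunction \cite[Theorem 5.50]{KM} gives \eqref{eq:lct}.

Let $y \in F$ be a very general closed point, and let $\mfc_q \subset \mcO_X$ be the restriction of $\mfa_q$ to $\{ y \} \times X$. This is a graded sequence of nonzero ideals. Only countably many $q$ and $L$ occur. Hence generic smoothness of log resolutions and generic base change give, for all of them,
\[
\lct (X, \mfc_q) \le a_j/q \quad (q > 0), \qquad h^0 (X, L \otimes \mfc_q) = \dim_{\kappa} H^0 (X_{\kappa}, L \otimes \mfb_q).
\]

{\it Step 2: choice of $v$.} Take an integer $N$ with $1 - a_j/N \ge 1/(1+\eps)$. Let $\mcJ$ be the asymptotic multiplier ideal of $\mfc_{\bullet} \mcO_{\tilde{X}}$ with exponent $N$. Then $\mcJ = \mcJ (\tilde{X}, \mfc_p^{N/p})$ for some $p > 0$. By subadditivity \cite[Theorem 11.2.3]{La}, we have $\mfc_q^N \mcO_{\tilde{X}} \subset \mfc_{Nq} \mcO_{\tilde{X}} \subset \mcJ^q$ for all $q > 0$. Let $E$ compute $\lct (X, \mfc_p)$. As $A_{\tilde{X}} (E) \le A_X (E)$, we obtain
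\[
\frac{\ord_E \mfc_q}{q} \ge \frac{\ord_E \mcJ}{N} \ge \frac{\ord_E \mfc_p}{p} - \frac{A_{\tilde{X}} (E)}{N} \ge A_X (E) \left( \frac{1}{a_j} - \frac{1}{N} \right).
\]
So $v = (a_j/A_X (E)) \ord_E$ satisfies $A_X (v) = a_j$ and $(1+\eps) v (\mfc_q) \ge q$. It follows that for all $q \in \mbZ$,
\begin{equation} \label{eq:rank}
\dim_{\kappa} H^0 (X_{\kappa}, L \otimes \mfb_q) \le \# \{ i \mid (1+\eps) v (s_i) \ge q \}.
\end{equation}

{\it Step 3: counting.} Filter $R_1$ by the order $b$ of vanishing along $F$, using only $b = 0$ when $c = 0$. A local trivialization and a local equation of $F$ identify the graded pieces with finite dimensional $\mbC$-subspaces $\Lambda_b \subset \kappa$. Suppose that $s \in R_1 \otimes R_2$ has order $b$ along $F \times X$ and $u_j (s) \ge t$. Then its leading term lies in
\[
(\Lambda_b \otimes R_2) \cap \Gamma_b, \quad \text{where } \Gamma_b = H^0 (X_{\kappa}, L \otimes \mfb_{\lceil t - c b \rceil}) \subset \kappa \otimes R_2.
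\]
The projection of $\kappa \otimes R_2$ to a suitable set of $\dim_{\kappa} \Gamma_b$ coordinates, with respect to $\{ s_i \}$, is injective on $\Gamma_b$. Hence the intersection has dimension at most $\dim_{\mbC} \Lambda_b \cdot \dim_{\kappa} \Gamma_b$ over $\mbC$. Summing over $b$ and using \eqref{eq:rank} gives \eqref{eq:count}.
\end{proof}

\subsection{Ramification} \label{sec:ram}

Let $F$ be an exceptional prime divisor over $Z_k$. Let $G$ be a prime divisor over $X^k$ lying above it, with ramification index $e$. The map $\pi$ is \'etale in codimension one, so
\[
K_{X^k} = \pi^* K_{Z_k}, \qquad A_{X^k} (G) = e A_{Z_k} (F)
\]
(see the proof of \cite[Proposition 5.20]{KM}). The index $e$ is unbounded as $k$ grows, but a bounded number of increments already exceeds it.

\begin{Lem} \label{lem:ram}
Let $r \ge \iota + 1$. After renumbering the factors of $X^k$, the sum $a$ of the $\min \{ r, k \}$ largest increments of $u = \ord_G$ satisfies $a \ge (1 + 1/\iota) e$.
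\end{Lem}

\begin{proof}
Suppose that $e = 1$. If at least $r$ increments are nonzero, then $a \ge r/\iota \ge 1 + 1/\iota$. Otherwise $a = A_{X^k} (G)$, which lies in $\frac{1}{\iota} \mbZ$ and exceeds $1$ because $X^k$ is terminal.

Suppose that $e > 1$. The inertia group of $u$ in $\mfS_k$ is cyclic of order $e$. A generator $\sigma$ acts trivially on the residue field, and multiplies the class of a uniformizer by a primitive $e$th root of unity $\zeta$. Consequently, if a rational function $g$ is an eigenvector of $\sigma$, its eigenvalue is $\zeta^{u (g)}$.

Renumber the factors so that $(1 \, 2 \cdots q)$ is a cycle of $\sigma$, with $q \ge 2$. Then $q$ divides $e$. The center of $u_q$ on $\tilde{X}^q$ is fixed pointwise by $\sigma$, so it lies in the diagonal. At a closed point of the center, choose local coordinates that are eigenvectors of $\sigma$. Each eigenvalue $\zeta^{ie/q}$, $0 \le i < q$, occurs $n$ times. A coordinate with this eigenvalue has value at least $ie/q$, since its value is nonnegative and congruent to $ie/q$ modulo $e$. The sum of the coordinate hyperplanes is log canonical, and therefore
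\[
a_1 + \dots + a_q = A_{X^q} (u_q) \ge A_{\tilde{X}^q} (u_q) \ge \frac{n (q-1)}{2} e \ge \frac{3 (q-1)}{2} e.
\]
If $q \le r$, this gives $a \ge 3e/2$. If $q > r$, it gives $a \ge \frac{r}{q} \cdot \frac{3 (q-1)}{2} e \ge 3e/2$. Since $\iota \ge 2$, we are done.
\end{proof}

In particular $A_{Z_k} (F) \ge a/e > 1$, so $Z_k$ is terminal. Since $H^1 (\mcO_{\tilde{X}}) = 0$, we have $\operatorname{Pic} (\tilde{X}^k) = \operatorname{Pic} (\tilde{X})^{\oplus k}$. Thus every divisor class on $X^k$ is a sum of pullbacks from the factors. It follows that $Z_k$ is $\mbQ$-factorial, and that it is a Fano variety with the same Picard number as $X$.

\subsection{Symmetric base conditions}

Let $\Sigma$ be the sum of the distinct $\mfS_k$-conjugates of $G$, taken on a resolution $W \to X^k$ that contains all of them. Fix a rational number $t > 0$ and set
\[
p (l) = \frac{\vol (L_l - t \Sigma)}{\vol (L_l)} \in [0,1].
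\]
This is a symmetric function of $l$. The next lemma allows us to make the polarization very small on any few factors, if we enlarge it slightly on the others.

\begin{Lem} \label{lem:shrink}
Let $I \subset \{ 1, \dots, k \}$ have $r \ge 1$ elements, and let $\eta, \eps \in (0,1)$ be rational. Set $l_j = \eta$ for $j \in I$ and $l_j = 1 + \eps$ for $j \notin I$. Then
\[
p (1, \dots, 1) \le p (l) + \frac{2}{\eps \eta^{nr} \lfloor k/r \rfloor}.
\]
\end{Lem}

\begin{proof}
We first vary the polarization on one group of factors. Write $X^k = Q \times Q'$, where $Q$ is a product of some of the factors, and let $d = \dim Q > 0$. Fix ample $\mbQ$-divisors $H$ on $Q$ and $H'$ on $Q'$. For rational $\lambda > 0$ set
\[
D_{\lambda} = \lambda H + H' - t \Sigma, \qquad \varphi (\lambda) = \vol (D_{\lambda})/\vol (\lambda H + H').
\]
We claim that $\varphi$ is nondecreasing and that
\begin{equation} \label{eq:onegroup}
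\varphi (1) - \varphi (\eta) \le \frac{2}{\eps \eta^d} \bigl( \varphi (1+\eps) - \varphi (1) \bigr).
\end{equation}
Since $H$ and $\eps$ are arbitrary, the first assertion amounts to $\varphi (1+\eps) \ge \varphi (1)$. For both we may assume that $D_1$ is big.

We use Okounkov bodies \cite{LM}. Take admissible flags on $Q$ and $Q'$ at general points, the first starting with a general member $\Theta$ of a very ample system $|m_0 H|$. Let $\Delta \subset \mbR^d$ and $\Delta'$ be the bodies of $H$ and $H'$. For the product flag, with $Q$ first, the body of $\lambda H + H'$ is $\lambda \Delta \times \Delta'$ by the K\"unneth formula. This flag lifts to $W$. Let $\Omega_{\lambda} \subset \lambda \Delta \times \Delta'$ be the body of $D_{\lambda}$, taken to be empty if $D_{\lambda}$ is not big. It fills the proportion $\varphi (\lambda)$ of $\lambda \Delta \times \Delta'$.

For $y \in \Delta'$, let $q (y) \in [0,1]$ be the proportion of $\Delta$ filled by the fiber of $\Omega_1$ over $y$. With the normalized Lebesgue measure on $\Delta'$, we have $\varphi (1) = \int q$. Multiplication by sections from $Q$ shows that
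\[
\Omega_1 + (\eps \Delta \times \{ 0 \}) \subset \Omega_{1+\eps}.
\]
Suppose that $q = q (y) > 0$ and put $x = q^{1/d}$. By the Brunn--Minkowski inequality, the fiber of $\Omega_{1+\eps}$ over $y$ fills a proportion of $(1+\eps) \Delta$ that is at least
\[
\left( \frac{x + \eps}{1+\eps} \right)^d \ge x^d + \frac{\eps}{1+\eps} d x^{d-1} (1-x) \ge q + \frac{\eps}{2} q (1-q).
\]
Hence
\begin{equation} \label{eq:up}
\varphi (1+\eps) - \varphi (1) \ge \frac{\eps}{2} \int q (1-q) \ge 0.
\end{equation}

The pullback of $\Theta$ to $W$ is the first member of the flag, and it is not contained in the augmented base locus of $D_1$. Put $b = (1-\eta)/m_0$, so that $D_{\eta} \sim_{\mbQ} D_1 - b \Theta$. By the slicing theorem \cite[Theorem 4.26]{LM}, $\Omega_{\eta}$ is, up to measure zero, a translate of $\Omega_1 \cap \{ x_1 \ge b \}$. In the same way $\eta \Delta$ is a translate of $\Delta \cap \{ x_1 \ge b \}$, so this slice has proportion $\eta^d$ in $\Delta$. A subset of proportion $q$ in $\Delta$ fills a proportion of the slice that is at least
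\[
\max \{ 0, 1 - (1-q) \eta^{-d} \} \ge q - \eta^{-d} q (1-q).
\]
Thus $\varphi (\eta) \ge \varphi (1) - \eta^{-d} \int q (1-q)$. With \eqref{eq:up} this proves the claim. In particular $p$ is nondecreasing in each variable.

Now choose $B = \lfloor k/r \rfloor$ disjoint blocks of $r$ factors. Let $l^{(i)}$ have entries $1+\eps$ on the first $i$ blocks and $1$ elsewhere. The numbers $p (l^{(0)}) \le \dots \le p (l^{(B)})$ lie in $[0,1]$, so $p (l^{(i)}) - p (l^{(i-1)}) \le 1/B$ for some $i$. Apply \eqref{eq:onegroup} to the $i$th block at $l^{(i-1)}$. It shows that replacing the entries in this block by $\eta$ lowers $p$ by at most $2/(\eps \eta^{nr} B)$. Raising all the other entries to $1+\eps$ does not lower $p$. The resulting vector is a permutation of $l$, and $p$ is symmetric.
\end{proof}

\section{Upper bounds} \label{sec:upper}

In this section we bound the volume of every linear system on $Z_k$ that can be simplified.

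\begin{Prop} \label{prop:upper}
\begin{enumerate}
\item If $X$ is K-stable, then $\sd (Z_k) \to 0$.
\item If $X$ is K-semistable, then $\limsup \sd (Z_k) \le 1/2$.
\item In all cases $\liminf \frac{1}{k} \log (1 - \sd (Z_k)) \ge h (X)$.
\end{enumerate}
\end{Prop}

The three proofs share the following setting. Put $c = 1/(2 \iota + 2)$, and fix a rational $\eta \in (0,1)$ with $2 \eta/\alpha \le c$. Fix $r \ge \iota + 1$ and let $k > r$.

Let $\mcM \subset \left| -m K_{Z_k} \right|$ be simplified by some map. Take $F$ as in Lemma \ref{lem:NF}(1), and take $G$, $e$ and a numbering of the factors as in Lemma \ref{lem:ram}. Let $I$ be the set of indices of $r$ largest increments, and put
\[
a = \sum_{j \in I} a_j, \qquad a' = \sum_{j \notin I} a_j, \qquad t = \frac{1}{m} \ord_G (\pi^* \mcM).
\]
By Lemmas \ref{lem:NF}(1) and \ref{lem:ram},
\begin{equation} \label{eq:t}
t > a + a' - e \ge a' + 2 c a.
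\end{equation}
The members of $\pi^* \mcM$ are $\mfS_k$-invariant, so they vanish to order at least $mt$ along every conjugate of $G$. Pulling back by $\pi$ multiplies both the numerator and the denominator of $\nu (\mcM)$ by $k!$. Hence
\begin{equation} \label{eq:nu}
\nu (\mcM) \le p (1, \dots, 1).
\end{equation}
Given $\eps > 0$, take $v_j$ and $Y_j$ as in Lemma \ref{lem:dom}, and set $Y = \sum_{j \notin I} Y_j$. Theorem \ref{thm:delta} gives
\begin{equation} \label{eq:bounds}
\sum_{j \in I} T (v_j) \le \frac{a}{\alpha}, \qquad 0 \le Y_j \le \frac{a}{\alpha r} \quad (j \notin I), \qquad \Mean Y \le \frac{a'}{\delta}.
\end{equation}

\subsection{K-stable and K-semistable varieties}

\begin{proof}[Proof of Proposition \ref{prop:upper}(1) and (2)]
Take $\eps = 1/\lceil k^{3/4} \rceil$. Apply Lemma \ref{lem:shrink} to \eqref{eq:nu}, and then apply Lemma \ref{lem:dom}, using $\Sigma \ge G$. The factors in $I$ contribute $(1+\eps) \eta \sum_{j \in I} Y_j \le c a$, and $(1+\eps)^2 \le 1 + 3\eps$. So by \eqref{eq:t},
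\begin{equation} \label{eq:main}
\nu (\mcM) \le \Prob (\mathcal{E}) + \frac{2}{\eps \eta^{nr} \lfloor k/r \rfloor}, \qquad \mathcal{E} = \{ (1+3\eps) Y \ge a' + c a \}.
\end{equation}
For fixed $r$ the second term tends to $0$ as $k \to \infty$, independently of $\mcM$.

Suppose that $\delta > 1$. Choose $0 < c' \le c$ with $1/\delta < 1 - c'$. For large $k$ we have $(1+3\eps) \Mean Y \le (1-c') a'$, so $\mathcal{E}$ implies $Y - \Mean Y \ge c' (a + a')/4$. By \eqref{eq:bounds},
\[
\Var Y \le \sum_{j \notin I} \Mean (Y_j^2) \le \frac{a a'}{\alpha r}.
\]
Chebyshev's inequality gives $\Prob (\mathcal{E}) \le 16/(\alpha c'^2 r)$. Thus $\limsup \sd (Z_k) \le 16/(\alpha c'^2 r)$, and (1) follows by letting $r \to \infty$.

Suppose that $\delta \ge 1$, and write $\Var Y = s^2$ with $s \ge 0$. We have $\Mean Y \le a'$. We also have $\Mean Y \le C_n \sqrt{k} \, s$, by \eqref{eq:var} and the Cauchy--Schwarz inequality. Hence $\mathcal{E}$ implies
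\[
(1+3\eps) (Y - \Mean Y) \ge c a - \omega s, \qquad \omega = 3 C_n \eps \sqrt{k}.
\]
Note that $\omega \to 0$ as $k \to \infty$. Assume that $\omega \le c/2$.

If $s \le a/\sqrt{r}$, then $\mathcal{E}$ implies $Y - \Mean Y \ge c a/8$, and Chebyshev's inequality gives $\Prob (\mathcal{E}) \le 64/(c^2 r)$. If $s > a/\sqrt{r}$, we use that $\mathcal{E}$ implies $Y - \Mean Y \ge - \omega s$. The Berry--Esseen inequality and \eqref{eq:bounds} then give
\[
\Prob (\mathcal{E}) \le \frac{1}{2} + \omega + \frac{a}{\alpha r s} \le \frac{1}{2} + \omega + \frac{1}{\alpha \sqrt{r}}.
\]
Neither bound depends on $\mcM$. Letting first $k \to \infty$ and then $r \to \infty$ in \eqref{eq:main} proves (2).
\end{proof}

\subsection{The exponential rate}

\begin{proof}[Proof of Proposition \ref{prop:upper}(3)]
Take $r = \iota + 1$. By \eqref{eq:t} we can choose $\eps > 0$, depending on $\mcM$, with $(1+\eps)(a' + c a) < t$. Apply Lemma \ref{lem:dom} with $l = (1, \dots, 1)$ to \eqref{eq:nu}. This gives
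\[
1 - \nu (\mcM) \ge \Prob \Bigl( \sum_{j=1}^k Y_j \le a' + c a \Bigr) \ge \eta^{nr} P_0, \qquad P_0 = \Prob (Y \le a').
\]
For the second inequality we require $Y_j \le \eta T (v_j)$ for $j \in I$, and use \eqref{eq:tails}, \eqref{eq:bounds} and independence. It is now enough to prove
\begin{equation} \label{eq:rev}
\exp (k h (X)) \le k P_0^{1-1/k}.
\end{equation}

This is clear if $P_0 = 1$, so assume that $P_0 < 1$. Then $a' > 0$, and $P_0 > 0$ by \eqref{eq:tails}. The distribution function of $Y$ is log-concave, so there is $\theta > 0$ with
\[
\Prob (Y \le a' + y) \le \min \{ 1, P_0 \exp (\theta y) \} \qquad (y \in \mbR).
\]
Put $\theta' = (1 - 1/k) \theta$. Integrating this bound, we find
\[
\Mean \exp (\theta' (a' - Y)) = \int_{\mbR} \theta' \exp (-\theta' y) \Prob (Y \le a' + y) \, dy \le k P_0^{1-1/k}.
\]
The left-hand side is the product over $j \notin I$ of the numbers $\Mean \exp (A_X (\theta' v_j) - Y_{\theta' v_j})$. Each of these is at least $\exp (h (X))$, and $h (X) \le 0$. This proves \eqref{eq:rev}.
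\end{proof}

\section{Lower bounds} \label{sec:lower}

It remains to construct large linear systems that can be simplified when $X$ is not K-stable.

\begin{Prop} \label{prop:lower}
\begin{enumerate}
\item If $X$ is not K-stable, then $\liminf \rd (Z_k) \ge 1/2$, and $\sd (Z_k) > 1/3$ for all $k \ge n+2$.
\item If $X$ is K-unstable, then $\rd (Z_k) \to 1$.
\item In all cases $\limsup \frac{1}{k} \log (1 - \rd (Z_k)) \le h (X)$.
\end{enumerate}
\end{Prop}

For a prime divisor $E$ over $X$, write $A$, $S$ and $T$ for $A_X (E)$, $S (\ord_E)$ and $T (\ord_E)$. Let $Y^{(k)}$ be the sum of $k$ independent copies of $Y_{\ord_E}$.

\begin{Lem} \label{lem:construct}
Let $t$ be rational with $k A \le t < (k-1) T$, and put $P_t = \Prob (Y^{(k)} \ge t)$. Then $\sd (Z_k) \ge P_t$. If moreover
\begin{equation} \label{eq:other}
P_t > \left( \frac{kT - t}{kT - kA} \right)^{nk},
\end{equation}
then $\rd (Z_k) \ge P_t$.
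\end{Lem}

\begin{proof}
Realize $E$ as a smooth divisor on a smooth model $X'$ of $X$. Let $G$ be the exceptional divisor of the blowup of $(X')^k$ along $E^k$. Then $A_{X^k} (G) = kA$. Tensor products of elements of a basis adapted to $\ord_E$ form a basis adapted to $\ord_G$, and their orders add. Hence
\[
\vol (-K_{X^k} - t G) = P_t \, (-K_{X^k})^{nk} > 0,
\]
and $\ord_G D \le kT$ for every effective $D \sim_{\mbQ} -K_{X^k}$.

Let $F$ be the divisor over $Z_k$ below $G$, and let $e$ be the ramification index. Since $G$ is $\mfS_k$-invariant, it is the only divisor above $F$. Pulling back by the normalization in $\mbC (X^k)$ of a smooth model containing $F$, we get
\[
\vol (-K_{Z_k} - (t/e) F) = P_t \, (-K_{Z_k})^{nk}.
\]
For sufficiently large and divisible $m$, let $\mcM_m \subset \left| -m K_{Z_k} \right|$ consist of the divisors of order at least $mt/e$ along $F$.

We check that $\mcM_m$ is mobile. As $t < (k-1) T$, there is a nonzero $s_0 \in H^0 (-m K_X)$ with $(k-1) \ord_E s_0 \ge mt$. For every $s \in H^0 (-m K_X)$, the symmetric section
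\[
\sum_{i=1}^k s (x_i) \prod_{j \ne i} s_0 (x_j)
\]
has order at least $mt$ along $G$. Suppose that $x_1, \dots, x_k$ are distinct and that $s_0$ vanishes at none of them except possibly $x_i$. Choose $s$ vanishing at each $x_j$ with $j \ne i$, but not at $x_i$. The section above is then nonzero at $(x_1, \dots, x_k)$. So the base locus of $\mcM_m$ has codimension at least $2$.

The volume of a big divisor is the upper limit of the normalized moving self-intersection numbers of its multiples \cite[Theorem 11.4.11]{La}. Therefore $\limsup \nu (\mcM_m) = P_t$.

Choose a rational number $\lambda$ with
\[
1 \le \frac{kT - kA}{kT - t} < \lambda < \frac{kT - kA + 1}{kT - t},
\]
and let $m > \lambda$. Let $g \colon W \to Z_k$ be a resolution that contains $F$ and on which the transform $\mcM_W$ of $\mcM_m$ is free. Suppose that $K_W + \frac{\lambda}{m} \mcM_W$ is pseudo-effective. Then for each rational $\gamma > 0$ there is an effective divisor
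\[
D_W \sim_{\mbQ} K_W + \frac{\lambda}{m} \mcM_W - \gamma g^* K_{Z_k}.
\]
Its pushforward satisfies $D \sim_{\mbQ} - (\lambda - 1 + \gamma) K_{Z_k}$. Comparing the coefficients of $F$ in $D_W$ and $g^* D$ gives $\ord_F D \ge \lambda t/e - A_{Z_k} (F) + 1$. Multiplying by $e$, we obtain
\[
(\lambda - 1 + \gamma) kT \ge \ord_G (\pi^* D) \ge \lambda t - kA + 1.
\]
For small $\gamma$ this contradicts the upper bound on $\lambda$.

By Lemma \ref{lem:NF}(2), each $\mcM_m$ is therefore simplified by some map, and $\sd (Z_k) \ge P_t$. If \eqref{eq:other} holds, then $\nu (\mcM_m) > \lambda^{-nk}$ whenever $\nu (\mcM_m)$ is close to $P_t$. The same lemma then gives $\rd (Z_k) \ge P_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $E$ be any prime divisor over $X$ with $S \ge A$. Then $T \ge \frac{n+1}{n} A$. For $k \ge n+2$ we may take $t = kA$ in Lemma \ref{lem:construct}, which gives
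\[
\sd (Z_k) \ge \Prob (Y^{(k)} \ge kS) > 1/3.
\]

Now take $t = kA + \lceil k^{1/4} \rceil$, which is allowed for large $k$. By the central limit theorem, $P_t \to 1/2$ if $S = A$, and $P_t \to 1$ if $S > A$. The right-hand side of \eqref{eq:other} is at most $\exp (-n k^{1/4}/(T-A))$, which tends to $0$. Hence $\rd (Z_k) \ge P_t$ for large $k$. By Theorem \ref{thm:delta}, a divisor with $S \ge A$ exists when $X$ is not K-stable, and one with $S > A$ exists when $X$ is K-unstable. This proves (1) and (2).

For (3) we may assume that $h (X) < 0$. Let $v = \theta \ord_E$ be any divisorial valuation such that
\[
w := \Mean \exp (A_X (v) - Y_v) < 1.
\]
Then $S > A$ by Jensen's inequality. With $t$ as above and $k$ large, Markov's inequality gives
\[
1 - \rd (Z_k) \le \Prob (Y^{(k)} < t) \le \Mean \exp (\theta (t - Y^{(k)})) = \exp (\theta \lceil k^{1/4} \rceil) \, w^k.
\]
The infimum of $\log w$ over these $v$ is $h (X)$, and (3) follows.
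\end{proof}

\begin{Rem}
The limit $0$ in Theorem \ref{mainthm} cannot be replaced by superrigidity of $Z_k$ for large $k$. Indeed, if $\alpha (X) < 1$, then $T > A$ for some $E$. Lemma \ref{lem:construct} shows that $\sd (Z_k) > 0$ for all large $k$, whether or not $X$ is K-stable.
\end{Rem}

\end{document}
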